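\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Diff}{\mathrm{Diff}_{\nu}({\mathbb C}^{2},0)}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{exa}{Example}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Horseshoes of tangent to the identity diffeomorphisms]
{Horseshoes of generic tangent to the identity diffeomorphisms in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC-class. Primary: 32H50, 37F80; Secondary: 37C15, 34M40}
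\maketitle

\section*{Abstract}
We prove that a generic tangent to the identity diffeomorphism of $(\C^2,0)$ has
horseshoes in every neighborhood of the origin. In particular it is not topologically
conjugate to the time one map of any flow. So the Camacho--Shcherbakov theorem has no
generic analogue in dimension two, which answers a question of Abate and Tovena in the
negative. The result holds on an open dense set for every order of tangency. For almost
every quadratic part we obtain an alternative: either there is an invariant analytic
curve through the origin or there are horseshoes.

The horseshoes are made of Long Orbits. These follow homoclinic trajectories through
infinity of the leading homogeneous vector field, and they are closed up by the
exponentially small splitting of the parabolic curves.

\section{Introduction}
This paper deals with the topological dynamics of tangent to the identity
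diffeomorphisms in two complex variables. For $\nu\geq 1$ let $H_\nu$ be the space of
homogeneous polynomial maps $\C^2\to\C^2$ of degree $\nu+1$, regarded as vector fields.
Let $\Diff$ be the set of holomorphic germs
\[ \varphi(z)=z+Q(z)+O(|z|^{\nu+2}),\qquad Q\in H_\nu\setminus\{0\}. \]
We call $Q$ the \emph{leading part} of $\varphi$. For $r>0$ let $E_\nu(r)$ be the affine
Banach space of bounded holomorphic maps $z+O(|z|^{\nu+1})$ on the ball of radius $r$,
with the supremum distance.

\begin{defi}
A \emph{horseshoe of period $p$} of $\varphi$ in a ball $U$ is a compact set $\Lambda$
such that $\varphi^j(\Lambda)\subset U\setminus\{0\}$ for $0\leq j\leq p$,
$\varphi^p(\Lambda)=\Lambda$, and $\varphi^p_{|\Lambda}$ is uniformly hyperbolic of saddle
type and topologically conjugate to the full shift on two symbols. We say that
$\varphi\in\Diff$ is \emph{chaotic} if there is $C>0$ such that, for every large $p$,
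$\varphi$ has a horseshoe of period $p$ in the ball $|z|<C(\log p)^{-1/\nu}$.
\end{defi}

\begin{teo}[Main Theorem]\label{teo:main}
For each $\nu\geq1$ there is an open set $\QQ_\nu\subset H_\nu$ of full measure with the
following properties.
\begin{enumerate}
\item Let $\nu=1$ and let $\varphi$ have leading part in $\QQ_1$. Then $\varphi$ has a smooth
invariant analytic curve through the origin, or $\varphi$ is chaotic.
\item For all $\nu$ and $r$, the chaotic germs contain an open dense subset of
$E_\nu(r)$. The same is true among the elements of $E_\nu(r)$ having any prescribed
finite jet with leading part in $\QQ_\nu$.
\end{enumerate}
\end{teo}

The set $\QQ_\nu$ is explicit (Definition \ref{def:hom}). It contains every $Q$ whose
$\nu+2$ characteristic lines are distinct and have indices with rationally independent real parts.

\subsection{Topological classification}
In one variable, Camacho \cite{Ca} and Shcherbakov \cite{Shch} proved that a tangent to
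the identity germ is topologically conjugate to the time one map of its leading
homogeneous vector field. Abate and Tovena asked whether generic germs in several
variables are also modeled on time one maps of homogeneous vector fields. This was a
motivation for their study of the real flows of such fields \cite{AT}; see also
\cite{Ab11}.

Obstructions have been found in special classes. Rib\'on studied unfoldings
$(x,y)\mapsto(x,f(x,y))$, that is, germs with the first integral $x$ \cite{Ri10,Ri12}.
When the fixed point splits, he proved that a fibered topological conjugacy is holomorphic
or anti-holomorphic on $x=0$, unless the unperturbed maps embed in analytic flows. Astorg and
Boc Thaler found topological invariants for a class of skew products \cite{ABT}. All
these germs preserve a fibration, which is a condition of infinite codimension. For
generic germs the Main Theorem gives the following answer.

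\begin{cor}\label{cor:flow}
No positive iterate of a chaotic germ is topologically conjugate to the time one map of a
continuous local flow fixing the origin. In particular, the elements of an open dense subset of
$E_\nu(r)$ are not topologically conjugate to the time one map of any vector field.
\end{cor}

\begin{cor}\label{cor:jet}
No germ with leading part in $\QQ_\nu$ is topologically determined by a finite jet.
\end{cor}

\subsection{Long Orbits and parabolic curves}
\'Ecalle \cite{Ec} and Hakim \cite{Ha} attached attracting and repelling parabolic curves
to each non-degenerate characteristic line. A repelling curve and an adjacent attracting
curve are graphs over a common sector. We call such a pair a \emph{gate}, and say that it
\emph{splits} if the two graphs are different. For the time one map of $Q$ both graphs
lie in the characteristic line. In general they are exponentially close.

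An orbit close to an attracting curve can approach the origin, stay there for a long time,
and leave along a repelling curve. After rescaling it follows a real trajectory of $Q$
that goes from infinity to infinity in finite time. Such homoclinic trajectories were
introduced in one variable in \cite{DES}, and they generate the Long Orbits of
\cite{Ri10,Ri12}. For related Lavaurs type limits in two variables see \cite{ABT,BT}.
A \emph{cycle} consists of two gates joined by two homoclinic trajectories
(Definition \ref{def:hom}).

\begin{teo}[General Theorem]\label{teo:general}
Let $\varphi\in\Diff$ have leading part in $\QQ_\nu$. Suppose that there is a cycle whose
two gates split. Then $\varphi$ is chaotic. Moreover, every neighborhood of the origin
contains a continuum of orbits that converge to $0$ in both time directions and have no limit
tangent direction.
\end{teo}

For an unfolding, the length of a Long Orbit is governed by the parameter $x$, which is
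constant along orbits. Here it is governed by the distance to the attracting curve. A split
gate changes this distance by an amount that depends on the phase of the orbit. This feedback
creates the horseshoes.

The way we build orbits from boundary value problems goes back to Shilnikov \cite{Shi}. Moser
\cite{Mo} obtained horseshoes from a parabolic point with a transversal homoclinic orbit.
Our hypotheses involve no homoclinic orbit of $\varphi$, and the horseshoes shrink to the
fixed point. The form of the splitting is classical \cite{Ec,GS}, and germs without invariant
analytic curves appear in \cite{Ri05}. Our search for homoclinic trajectories on the boundary
of a maximal disc is in the spirit of Veech's Delaunay partitions \cite{Ve}. We prove
everything that we need about these objects.

\subsection{Consequences and limits}
A horseshoe of period $p$ carries entropy $(\log 2)/p$. Hence a chaotic germ has
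topological entropy at least $\exp(-C'\rho^{-\nu})$ on the set of points whose orbits stay in
the closed ball of radius $\rho$, for all small $\rho$. It also has infinitely many saddle
periodic orbits in every neighborhood of the origin.

We do not obtain a topological classification of generic germs. We also make no claim about
generic germs in dimension three or more.

\subsection{Outline of the paper}
Section \ref{sec:hom} proves that almost every $Q$ has a homoclinic trajectory. Section
\ref{sec:curves} studies the parabolic curves and their splitting. Long Orbits are
constructed in Section \ref{sec:long}. They are concatenated in Section \ref{sec:horse},
where the results of the introduction are proved. Section \ref{sec:build} contains examples.

\section{Notations}
We put $\kappa=1/\nu$. We write $F\asymp G$ if $F/G$ is bounded above and below by
positive constants. Powers are taken with the principal branch. We denote by $\pi$ both the
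usual constant and the projection $\C^2\setminus\{0\}\to{\mathbb P}^1(\C)$.

\begin{defi}
We say that $Q=(Q_1,Q_2)\in H_\nu$ is \emph{simple} if $xQ_2-yQ_1$ is a product of $\nu+2$
pairwise independent linear forms $\ell_j$. The lines $\ell_j=0$ are the
\emph{characteristic lines}, and $\LL$ is their union. The \emph{indices} $\theta_j$ are
defined by
\begin{equation}\label{equ:theta}
\nu\,\frac{Q_2\,dx-Q_1\,dy}{xQ_2-yQ_1}=\sum_j\theta_j\frac{d\ell_j}{\ell_j},
\qquad \sum_j\theta_j=\nu .
\end{equation}
We say that $Q$ is \emph{hyperbolic} if it is simple and $\re\theta_j\neq0$ for every $j$. A
characteristic line with $\re\theta_j>0$ is a \emph{saddle line}.
\end{defi}

The set $\LL$ is invariant by $Q$, and the vectors $z$ and $Q(z)$ are independent outside $\LL$.
The function $\sum\theta_j\log\ell_j$ is a multi-valued first integral. The fields $Q$ and
$-Q$ have the same indices. Any choice of $\nu+2$ lines and of indices with sum $\nu$
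determines $Q$ up to a factor. Hence almost every $Q$ is simple and has numbers
$\re\theta_j$ that are linearly independent over ${\mathbb Q}$.

From now on $Q$ is hyperbolic. Then it does not vanish on any characteristic line.

\begin{defi}
A vector $e\neq0$ is \emph{attracting} if $Q(e)=-\kappa e$, and \emph{repelling} if
$Q(e)=\kappa e$. Linear coordinates are \emph{adapted} to an attracting vector $e$ if
$e=(1,0)$. In adapted coordinates we put
\[ t=x^{-\nu},\qquad u=y/x, \]
and we describe a point by $(t,u)$, with $x=t^{-\kappa}$. A repelling vector is an attracting
vector for $-Q$ and $\varphi^{-1}$, and we use the corresponding adapted coordinates. We choose
these so that $u$ is the same function for all vectors in one line.
\end{defi}

In adapted coordinates $Q$ reads
\[ \dot t=g_1(u),\quad \dot u=g_2(u)/t,\qquad g_1(u)=1+O(u),\quad g_2(u)=Bu+O(u^2). \]
The form in Eq. (\ref{equ:theta}) equals $\nu\,dx/x+g_1\,du/g_2$. So $B=1/\theta$, where $\theta$ is the
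index of the line. We write $\beta=\re B$; saddle lines are those with $\beta>0$. For small
$x$ and $|u|\leq1$, the map $\varphi$ sends $(t,u)$ to $(T,U)$, where
\begin{equation}\label{equ:TU}
T=t+g_1(u)+O(|t|^{-\kappa}),\qquad U=u+\frac{g_2(u)+O(|t|^{-\kappa})}{t}.
\end{equation}
These estimates can be differentiated in $u$ for $|u|\leq 1/2$.

\begin{defi}
A \emph{gate} is a pair $(e,\epsilon)$, where $e$ is an attracting vector in a saddle line
and $\epsilon=\pm1$. Its repelling vector is $e'=\exp(-i\epsilon\pi\kappa)\,e$. On the half
plane $\epsilon\im t>0$, the coordinates adapted to $e'$ are $(t',u)$ with
$t'=\exp(-i\epsilon\pi)\,t$.
\end{defi}

\begin{defi}\label{def:hom}
Let $e$ be an attracting vector and $e'$ a repelling vector, both in saddle lines. A
\emph{homoclinic trajectory} from $e$ to $e'$ is a solution $Z:(0,1)\to\C^2$ of
$\dot Z=Q(Z)$ such that
\[ \lim_{s\to0}s^\kappa Z(s)=e,\qquad \lim_{s\to1}(1-s)^\kappa Z(s)=e'. \]
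We denote by $\QQ_\nu$ the set of hyperbolic $Q$ having a homoclinic trajectory. A
\emph{cycle} consists of two gates, possibly equal, and a homoclinic trajectory from the
attracting vector of each gate to the repelling vector of the other one.
\end{defi}

\begin{rem}\label{rem:cycle}
Every $Q\in\QQ_\nu$ has a cycle. Indeed, let $\omega=\exp(-i\pi\kappa)$, so that
$Q(\omega z)=-\omega Q(z)$. If $Z$ is homoclinic from $e$ to $e'$, then $\omega Z(1-s)$ is
homoclinic from $\omega e'$ to $\omega e$. So the gates $(e,+1)$ and $(\omega e',-1)$ form a
cycle. If $\nu=1$, the repelling vector of a gate does not depend on its sign. In that case
$(e,\epsilon_0)$ and $(-e',\epsilon_1)$ form a cycle for all choices of signs.
\end{rem}

\section{Dynamics of homogeneous vector fields}\label{sec:hom}
If $Z$ is a solution of $Q$, so is $c^\kappa Z(cs+d)$. Moreover
$Y(\tau)=\exp(\kappa\tau)Z(\exp\tau)$ is a solution of
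\[ W(z)=Q(z)+\kappa z . \]
The non-zero singular points of $W$ are the attracting vectors. At such a point the
eigenvalues of $W$ are $-1$, along the characteristic line, and $B$.

Let $e$ be an attracting vector in a saddle line. The unstable manifold of $e$ for the real
flow of $W$ is a holomorphic curve, on which $W$ is linearizable. So it has a parametrization
$\Xi:(\C,0)\to(\C^2,e)$, depending continuously on $Q$, such that
\[ B\xi\,\Xi'(\xi)=W(\Xi(\xi)),\qquad u(\Xi(\xi))=\xi+O(\xi^2). \]
Consequently the solutions of $Q$ with $s^\kappa Z(s)\to e$ as $s\to0^+$ are exactly
\begin{equation}\label{equ:Za}
Z^e_a(s)=s^{-\kappa}\,\Xi(as^B),\qquad a\in\C .
\end{equation}
This formula holds for small $s$, and we continue $Z^e_a$ as a solution. The parameter is
$a=\lim_{s\to0} u(Z(s))s^{-B}$. For a repelling vector $e'$ we define solutions $Z^{e'}_b$ of $-Q$
in the same way.

A homoclinic trajectory from $e$ to $e'$ satisfies
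$Z(s)=Z^e_{a^*}(s)=Z^{e'}_{b^*}(1-s)$ for some $a^*,b^*$, which we call its
\emph{parameters}. They are non-zero, because $Z^e_0(s)=s^{-\kappa}e$ does not blow up at $s=1$. In particular $Z$
avoids $\LL$.

\begin{lem}\label{lem:transv}
The map $(a,b)\mapsto Z^e_a(1/2)-Z^{e'}_b(1/2)$ has a non-degenerate zero at $(a^*,b^*)$.
In particular $\QQ_\nu$ is open.
\end{lem}
\begin{proof}
For $c$ close to $1$ and $a=a^*c^B$ we have $Z^e_a(s)=c^\kappa Z(cs)$. Put $z=Z(1/2)$.
Differentiating in $c$, we see that $\partial_aZ^e_a(1/2)$ at $a^*$ is a non-zero multiple of
$\kappa z+Q(z)/2$. Likewise $\partial_bZ^{e'}_b(1/2)$ at $b^*$ is a non-zero multiple of
$\kappa z-Q(z)/2$. These vectors are independent since $z\notin\LL$. A non-degenerate zero
persists when $Q$ is perturbed.
\end{proof}

The next result is the main one of this section. Together with Lemma \ref{lem:transv} it
shows that $\QQ_\nu$ is open and has full measure.

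\begin{pro}\label{pro:hom}
Suppose that $Q$ is simple and that the numbers $\re\theta_j$ are linearly independent over
${\mathbb Q}$. Then $Q\in\QQ_\nu$.
\end{pro}

We need two lemmas. Both use that, for a solution $Z$ not contained in $\LL$, the map
$\pi\circ Z$ omits $\nu+2\geq3$ values.

\begin{lem}\label{lem:radius}
Let $r(z)$ be the radius of the largest disc centered at $0$ on which the solution of $Q$ with
initial value $z\neq0$ is holomorphic. Then $r(z)\asymp|z|^{-\nu}$.
\end{lem}
\begin{proof}
By homogeneity we can suppose $|z|=1$. The lower bound is Cauchy's existence theorem. Suppose
that $z_n\to z$ and $r(z_n)\to\infty$, and let $Z_n$ be the corresponding solutions. On a
characteristic line $\dot t=1$, so $r$ is bounded on the unit vectors of $\LL$. Hence we can suppose
$z_n\notin\LL$.

By the theorems of Montel and Picard, a subsequence of $\pi\circ Z_n$
converges to a constant, locally uniformly on $\C$. So the solution through $z$ stays in a
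line, and $z\in\LL$. In coordinates adapted to this line, $u(Z_n)\to0$. The functions $t(Z_n)$
are therefore holomorphic and zero-free on larger and larger discs, and their derivatives $g_1(u(Z_n))$
tend to $1$. They converge to $s\mapsto t(z)+s$, which has a zero. This contradicts Hurwitz's
theorem.
\end{proof}

\begin{lem}\label{lem:compact}
Under the hypothesis of Proposition \ref{pro:hom}, every non-empty compact set $K$ that is
invariant by the real flow of $W$ meets $\LL$.
\end{lem}
\begin{proof}
Suppose $K\cap\LL=\emptyset$, and let $Y$ be a solution of $W$ with $Y(0)\in K$. By compactness
$Y$ is holomorphic on a strip $|\im\tau|<\eta$ with $0<\eta<\pi/2$. Then
$Z(s)=s^{-\kappa}Y(\log s)$ is a solution of $Q$ on the convex sector
$\Sigma=\{|\arg s|<\eta\}$, and it avoids $\LL$.

Choose real numbers $\tau_1$ and $\tau_2\geq\tau_1+1$ such that $Y(\tau_1)$ and $Y(\tau_2)$ are very close.
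The solutions $Z_k(s)=\exp(\kappa\tau_k)Z(s\exp\tau_k)$ satisfy $Z_k(1)=Y(\tau_k)$. Since
$z$ and $Q(z)$ are independent on $K$, there are $\alpha,\alpha'\in\C$, as small as we wish, with
$Z_2(1)=\exp(\kappa\alpha)Z_1(1+\alpha')$. By uniqueness of solutions,
\[ Z_2(s)=\exp(\kappa\alpha)\,Z_1\big(1+\alpha'+(s-1)\exp\alpha\big) \]
near $s=1$. Put $\tau_0=\tau_2-\tau_1-\alpha$. We obtain an affine map $\gamma$, with derivative
$\exp(-\tau_0)$, such that
\begin{equation}\label{equ:gamma}
Z(\gamma(s))=\exp(\kappa\tau_0)\,Z(s)
\end{equation}
near $s=\exp\tau_2$, and hence on the convex set $\Sigma\cap\gamma^{-1}(\Sigma)$. We can
suppose $\re\tau_0>0$ and $|\im\tau_0|<\eta/4$.

The functions $\log\ell_j(Z)$ are single-valued on $\Sigma$. By Eq. (\ref{equ:gamma}),
replacing $s$ with $\gamma(s)$ increases them by $\kappa\tau_0+2\pi i m_j$, with $m_j\in\Z$. Since
$\sum\theta_j\log\ell_j(Z)$ is constant, $\tau_0=-2\pi i\sum m_j\theta_j$. The $m_j$ do not all
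vanish, so the hypothesis gives $\im\tau_0\neq0$.

Let $s_*$ be the fixed point of $\gamma$. For $c$ large, $G(\tau)=\pi(Z(s_*+\exp\tau))$ is defined
on the half strip $D=\{\re\tau>c,\ |\im\tau|<\eta/2\}$. It satisfies $G(\tau-\tau_0)=G(\tau)$
when both points are in $D$. Since $D$ is convex, $G$ descends to the image of $D$ in the
cylinder $\C/\tau_0\Z$. As $0<|\im\tau_0|<\eta$, this image contains a neighborhood of one end of
the cylinder, and $\tau$ tends to that end when $\re\tau\to\infty$ in $D$. By the great Picard
theorem $G$ has a limit there.

Thus $\pi(Y(\tau))$ converges as $\tau\to+\infty$ along the real axis. The limit set of $Y$ is
then a non-empty invariant subset of $K$ contained in one line. At its points $W$, and hence $Q$,
is tangent to that line. So they belong to $\LL$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:hom}]
The field $Q$ is hyperbolic, and it has a saddle line since $\sum\re\theta_j=\nu$. Let $e$ be an
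attracting vector in it. The map $\Xi$ is not entire. Otherwise
$\tau\mapsto\pi(\Xi(\exp(B\tau)))$ would be a non-constant entire map omitting three values.
Let $\xi_0$ be a singular point of $\Xi$ on its circle of convergence, and put
\[ Z(s)=s^{-\kappa}\,\Xi(\xi_0s^B). \]
This is a solution of $Q$ on $(0,1)$, and $s^\kappa Z(s)\to e$ as $s\to0$.

Let $s<1$ be close to $1$. Since $\beta>0$, the region $|s^B|<1$ contains a disc of center $s$ and
radius comparable to $1-s$. On the other hand $Z$ does not extend holomorphically to $1$. Hence
$r(Z(s))\asymp1-s$. By Lemma \ref{lem:radius}, the curve
$Y(\tau)=\exp(\kappa\tau)Z(1-\exp\tau)$ is bounded and bounded away from $0$ as
$\tau\to-\infty$. It is a solution of $W^-=-Q+\kappa z$. Its limit set $K$ is compact, invariant
by the real flow of $W^-$, and does not contain $0$.

On a characteristic line, in coordinates adapted to a repelling vector, $W^-$ reads
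$\dot t=1-t$. A non-constant solution has $t\to\infty$ as $\tau\to-\infty$, so it tends to the
origin. Therefore $K\cap\LL$ consists of repelling vectors. By Lemma \ref{lem:compact}, applied
to $-Q$, the set $K$ contains a repelling vector $e'$.

The point $e'$ is a hyperbolic singular point of the real flow of $W^-$. It is not a sink, since it
is a limit point of a non-constant solution as $\tau\to-\infty$. So it lies in a saddle line, and
its local stable manifold is contained in that line. If $K\neq\{e'\}$, then $Y$ comes
arbitrarily close to $e'$ and leaves a fixed neighborhood of $e'$ infinitely many times. By the
Hartman--Grobman theorem, $K$ would contain non-singular points of the local stable manifold,
which is impossible. Hence $K=\{e'\}$, and $Z$ is homoclinic from $e$ to $e'$.
\end{proof}

\section{Dynamics near saddle lines}\label{sec:curves}
Let $\varphi\in\Diff$ have hyperbolic leading part. Fix an attracting vector $e$ in a saddle line. For
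$R$ large consider the sectors
\[ S=\{|\arg(t-R)|<5\pi/6\},\qquad S'=\{|\arg(t-2R)|<3\pi/4\}. \]
On them $|t^B|\asymp|t|^\beta$. A sequence with $|t_{n+1}-t_n-1|\leq1/10$ that starts in one of
these sectors stays in it, and satisfies
\begin{equation}\label{equ:drift}
|t_n|\asymp|t_0|+n .
\end{equation}

\subsection{Parabolic curves}
The following curves are those of \'Ecalle and Hakim. We include the construction because we
need wide sectors and dependence on parameters.

\begin{pro}\label{pro:curve}
For $R$ large there is a unique holomorphic function $f=O(|t|^{-\kappa})$ on $S$ whose graph $u=f(t)$ is
forward invariant by $\varphi$. It depends continuously on $\varphi\in E_\nu(r)$, and
holomorphically on the parameter in a holomorphic family with fixed leading part.

Let $t\in S'$ and let $w$ be small. Write
$\varphi(t,f(t)+w)=(t_1,f(t_1)+w_1)$. Then
\begin{equation}\label{equ:step}
t_1=t+1+O(|w|+|t|^{-\kappa}),\qquad
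w_1t_1^{-B}=wt^{-B}\left(1+O\Big(\frac{|w|+|t|^{-\kappa}}{|t|}\Big)\right).
\end{equation}
The last factor is a holomorphic function of $(t,w)$.
\end{pro}
\begin{proof}
Put $G(t,u)=UT^{-B}-ut^{-B}$. Since $g_2(u)-Bug_1(u)=O(u^2)$, Eq. (\ref{equ:TU}) gives
\[ |G(t,u)|\leq C|t|^{-\beta-1}(|u|^2+|t|^{-\kappa}). \]
Let ${\mathcal F}$ be the set of holomorphic functions on $S$ with $|f|\leq C_1|t|^{-\kappa}$. It is convex,
and compact for the compact-open topology. For $f\in{\mathcal F}$ define
\[ (\Gamma f)(t)=-t^B\sum_{n\geq0}G(t_n,f(t_n)),\qquad t_0=t,\quad t_{n+1}=T(t_n,f(t_n)). \]
If $R$ is large in terms of $C_1$, Eq. (\ref{equ:drift}) gives
$|\Gamma f|\leq C_2|t|^{-\kappa}$, with $C_2$ independent of $C_1$. Take $C_1=C_2$. Then
$\Gamma$ is a continuous self-map of ${\mathcal F}$, so it has a fixed point $f$ by the
Schauder--Tychonoff theorem. This satisfies $f(t_1)t_1^{-B}=f(t)t^{-B}+G(t,f(t))$, which is
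the invariance of the graph. The same argument applies to functions of $t$ and a holomorphic
parameter.

Cauchy's estimates give $f'=O(|t|^{-1-\kappa})$ on $S'$. The function
$w_1=U(t,f(t)+w)-f(T(t,f(t)+w))$ vanishes at $w=0$. Its derivative in $w$ is
\[ \partial_uU-f'(T)\,\partial_uT=1+\frac Bt+O\Big(\frac{|w|+|t|^{-\kappa}}{|t|}\Big). \]
This and Eq. (\ref{equ:TU}) give Eq. (\ref{equ:step}).

Consider an orbit on a second invariant graph of the same type. Then $w_n=O(|t_n|^{-\kappa})$, so
$w_nt_n^{-B}\to0$. By Eq. (\ref{equ:step}) this limit is a non-zero multiple of $w_0$. So
$w_0=0$, and $f$ is unique. All constants are locally uniform in $\varphi$, when the adapted coordinates are chosen
continuously. Hence uniqueness and Montel's theorem imply continuity in $\varphi$.
\end{proof}

\subsection{Splitting}
Fix a gate $(e,\epsilon)$ with repelling vector $e'$. Let $u=f^+(t)$ be the curve associated to
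$(\varphi,e)$. Let $u=f^-(t)$ be the curve associated to $(\varphi^{-1},e')$, written in the
coordinate $t=\exp(i\epsilon\pi)t'$. For $R'$ large both functions are defined on the convex set
\[ {\mathcal O}=\{|\arg t-\epsilon\pi/2|<\pi/8,\ \epsilon\im t>R'\}. \]

\begin{defi}
The gate \emph{splits} if $\delta=f^--f^+$ does not vanish identically on ${\mathcal O}$.
\end{defi}

\begin{lem}\label{lem:glue}
Let $\nu=1$. If neither $(e,+1)$ nor $(e,-1)$ splits, then $\varphi$ has a smooth invariant
analytic curve through the origin.
\end{lem}
\begin{proof}
The two gates have the same attracting curve and the same repelling curve. These glue to a holomorphic
function $f=O(1/|t|)$ on a punctured neighborhood of $t=\infty$. The curve $y=xf(1/x)$ is
analytic at the origin and invariant.
\end{proof}

On the repelling curve $\varphi^{-1}$ acts by a map $h(t')=t'+1+O(|t'|^{-\kappa})$, and
$h'=1+O(|t'|^{-1-\kappa})$ on $S'$. So the derivatives of the iterates $h^n$ converge to a function
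$1+O(|t'|^{-\kappa})$. Hence $h^n-h^n(t_*')$ converges on $S'$, for any base point $t_*'$, and the
limit conjugates $h$ to the translation by $1$. Changing signs, we get a Fatou coordinate
$\zeta(t)$ of $\varphi$ on the repelling curve, with
\[ \zeta\circ\varphi=\zeta+1,\qquad d\zeta/dt=1+O(|t|^{-\kappa}). \]
It is injective on ${\mathcal O}$. By Rouch\'e's theorem its image contains a half strip
$|\re\zeta|\leq3$, $\epsilon\im\zeta\geq h_0$, on which $t/\zeta\to1$ at infinity.

\begin{pro}\label{pro:split}
If the gate splits, there are $c\neq0$ and an integer $m\geq1$ such that
\[ \delta(t)\,t^{-B}=c\,\exp(2\pi i\epsilon m\zeta)\,(1+o(1)) \]
as $\epsilon\im\zeta\to+\infty$, uniformly for $-1\leq\re\zeta\leq2$.
\end{pro}
\begin{proof}
We treat $\epsilon=1$; the other case is symmetric. Regard $\Delta=\delta t^{-B}$ as a function of
$\zeta$. Eq. (\ref{equ:step}), with $w=\delta(t)=O(|t|^{-\kappa})$, gives
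$\Delta(\zeta+1)=\Delta(\zeta)\exp\chi(\zeta)$, where $\chi=O(|\zeta|^{-1-\kappa})$ is holomorphic.
For $\im\zeta>h_0+1$ and $|\re\zeta|<5/2$ put
\[ \Phi(\zeta)=\int\frac{\chi(\xi)\,d\xi}{1-\exp(-2\pi i(\xi-\zeta))}. \]
The path goes horizontally from $ih_0$ to the line $\re\xi=\re\zeta-1/2$, and then up this
line. The kernel is bounded on the path. By Cauchy's theorem the path can be kept locally
constant, so $\Phi$ is holomorphic. The residue at $\xi=\zeta$ gives
$\Phi(\zeta+1)-\Phi(\zeta)=\chi(\zeta)$. By dominated convergence
$\Phi(\zeta)\to\int_{ih_0}^{i\infty}\chi$ as $\im\zeta\to\infty$, uniformly in $\re\zeta$.

Thus $\Delta\exp(-\Phi)$ is $1$-periodic and not identically zero. It tends to $0$ since $\beta>0$.
Its first non-zero Fourier term gives the result.
\end{proof}

Next we show that splitting is generic. Let $\varphi_\lambda$ be a holomorphic family with fixed
leading part, and suppose that the gate does not split for $\varphi_0$. Let $(t_n,u_n)_{n\in\Z}$ be
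the orbit under $\varphi_0$ of a point of the common graph over ${\mathcal O}$. Write $f$ for $f^+$ or
$f^-$, according to the sign of $n$. Define $A_n$ and $\mu_n$ by
\[ A_0=1,\quad \frac{A_{n+1}}{A_n}=\partial_uU-f'(t_{n+1})\,\partial_uT,\qquad
\mu_n=\partial_\lambda U-f'(t_{n+1})\,\partial_\lambda T, \]
where the derivatives are evaluated at $(t_n,u_n)$ and $\lambda=0$. As in Proposition
\ref{pro:curve}, $A_{n+1}/A_n=1+B/t_n+O(|t_n|^{-1-\kappa})$. Hence $|A_n|\asymp|n|^\beta$ for
$n\neq0$.

\begin{lem}\label{lem:mel}
We have $\partial_\lambda\delta(t_0)_{|\lambda=0}=\sum_{n\in\Z}\mu_n/A_{n+1}$.
\end{lem}
\begin{proof}
The functions $\psi^\pm=\partial_\lambda f^\pm_{|\lambda=0}$ are bounded, by Cauchy's estimates.
Differentiating the invariance equation $f(T(t,f(t)))=U(t,f(t))$ gives
\[ \frac{\psi(t_{n+1})}{A_{n+1}}-\frac{\psi(t_n)}{A_n}=\frac{\mu_n}{A_{n+1}}, \]
with $\psi=\psi^+$ for $n\geq0$ and $\psi=\psi^-$ for $n<0$. Sum these identities and use
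$|A_n|\to\infty$.
\end{proof}

\begin{pro}\label{pro:gen}
The splitting of a gate is an open condition in $E_\nu(r)$. It can be achieved by an arbitrarily
small polynomial perturbation of arbitrarily high order.
\end{pro}
\begin{proof}
Openness follows from the continuity of $f^\pm$. Suppose that the gate does not split for
$\varphi$. In adapted coordinates let $\varphi_\lambda=\varphi+\lambda(0,x^k)$, with
$k\geq k_0\geq\nu+2$. Then $\mu_n=x_n^k/x_{n+1}$. The sum in Lemma \ref{lem:mel} is
$\sum c_nx_n^{k-k_0}$, where the $c_n$ are non-zero, absolutely summable and independent of $k$.

The $x_n$ are distinct and tend to $0$. So $\sum c_n/(1-x_n\xi)$ is a meromorphic function of $\xi\in\C$
having poles, and its Taylor series is not zero. Hence the sum in Lemma \ref{lem:mel} is non-zero for
some $k\geq k_0$. For this $k$ the gate splits for all small $\lambda\neq0$.
\end{proof}

\section{Long Orbits}\label{sec:long}
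For $M>0$ and $N\in{\mathbb N}$ put
\[ \Omega(M,N)=\{t:\ M<|t|<N/M,\ |\arg t|<5\pi/8\}. \]
Let $e$ be an attracting vector in a saddle line, with parabolic curve $f$. We denote by
$z^e_N(t,a)$ the point with adapted coordinates
\[ \big(t,\ f(t)+a\,(t/N)^B\big). \]
For a repelling vector $e'$ we define $z^{e'}_N(t',b)$ in the same way, using $\varphi^{-1}$.

\begin{lem}\label{lem:shoot}
Let $A\subset\C$ be a compact set such that $Z^e_a$ is defined on $(0,1/2]$ for all $a\in A$. Then
\[ N^\kappa\varphi^n(z^e_N(t,a))\longrightarrow Z^e_a(1/2)\qquad\text{as }M\to\infty, \]
uniformly in $N$, $t\in\Omega(M,N)$, $a\in A$ and $|n-N/2|\leq1$. For $M$ large, the iterates
$\varphi^j(z^e_N(t,a))$ with $0\leq j\leq n$ have norm $O(|t|^{-\kappa})$.
\end{lem}
\begin{proof}
Write $(t_j,f(t_j)+w_j)$ for the $j$-th iterate, and put $v_j=w_jt_j^{-B}$. Thus $v_0=aN^{-B}$. Let
\[ \rho_j=|t_0|^{-\kappa}+\big((|t_0|+j)/N\big)^\beta . \]
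We claim that there is $s_0>0$ such that, for $M$ large and $j\leq s_0N$,
\begin{equation}\label{equ:boot}
t_j=t_0+j(1+O(\rho_j)),\qquad v_j=v_0(1+O(\rho_j)).
\end{equation}
Suppose that $|v_i|\leq2|v_0|$ and $|t_{i+1}-t_i-1|\leq1/10$ for $i<j$. Then $t_i\in S'$, and
Eq. (\ref{equ:drift}) gives $|w_i|\leq C((|t_0|+i)/N)^\beta$. Hence
\[ \sum_{i<j}\frac{|w_i|+|t_i|^{-\kappa}}{|t_i|}=O(\rho_j). \]
So Eq. (\ref{equ:step}) implies Eq. (\ref{equ:boot}), with constants independent of $j$. If $s_0$ is small and $M$
is large, $\rho_j$ is small and the two assumptions hold for $i=j$ too. This proves the claim
by induction.

Consider any sequence of data with $M\to\infty$ and $a\to a_\infty$. For $0<s\leq s_0$ and
$j=\lfloor sN\rfloor$, Eq. (\ref{equ:boot}) gives
\begin{equation}\label{equ:asym}
t_j/N=s(1+O(s^\beta))+o(1),\qquad u_j=a_\infty s^B(1+O(s^\beta))+o(1).
\end{equation}
The rescaled iterates $\tilde z_j=N^\kappa\varphi^j(z^e_N(t,a))$ equal $(t_j/N)^{-\kappa}(1,u_j)$ for $j\leq s_0N$.
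On bounded sets they satisfy
\[ \tilde z_{j+1}=\tilde z_j+N^{-1}\big(Q(\tilde z_j)+O(N^{-\kappa})\big). \]
This is a convergent Euler scheme for $Q$. Along a subsequence, $\tilde z_{\lfloor sN\rfloor}$
converges to a solution $Z(s)$ of $Q$ on $(0,s_0]$. By Eq. (\ref{equ:asym}),
$s^\kappa Z(s)\to e$ and $u(Z(s))s^{-B}\to a_\infty$ as $s\to0$. Therefore
$Z=Z^e_{a_\infty}$, by Eq. (\ref{equ:Za}). The Euler scheme then converges uniformly on a
neighborhood of $[s_0,1/2]$, which proves the first assertion.

The iterates have norm $O(|t_j|^{-\kappa})=O(|t_0|^{-\kappa})$ for $j\leq s_0N$, and norm
$O(N^{-\kappa})$ afterwards.
\end{proof}

The next proposition says that one can prescribe the length of a Long Orbit and the
coordinates $t$, $t'$ of its two ends. Its distances to the two parabolic curves are then almost
independent of $t$ and $t'$, after normalization.

\begin{pro}\label{pro:long}
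Let $Z$ be a homoclinic trajectory from $e$ to $e'$, with parameters $a^*,b^*$. For $M$ large there
are holomorphic functions $a_N(t,t')$ and $b_N(t,t')$ on $\Omega(M,N)^2$ such that
\[ \varphi^N\big(z^e_N(t,a_N)\big)=z^{e'}_N(t',b_N). \]
The intermediate iterates have norm $O(|t|^{-\kappa}+|t'|^{-\kappa})$. As $M\to\infty$ we have,
uniformly,
\[ a_N\to a^*,\qquad b_N\to b^*,\qquad
N^\kappa\varphi^{\lfloor N/2\rfloor}\big(z^e_N(t,a_N)\big)\to Z(1/2). \]
\end{pro}
\begin{proof}
Let $n=\lfloor N/2\rfloor$ and apply Lemma \ref{lem:shoot} to $\varphi$ and to $\varphi^{-1}$. On
a fixed neighborhood of $(a^*,b^*)$, the holomorphic map
\[ (a,b)\longmapsto N^\kappa\Big(\varphi^n\big(z^e_N(t,a)\big)-\varphi^{n-N}\big(z^{e'}_N(t',b)\big)\Big) \]
converges uniformly to $Z^e_a(1/2)-Z^{e'}_b(1/2)$. The derivatives converge too, by Cauchy's estimates. By Lemma
\ref{lem:transv}, the map has a unique zero in a smaller fixed neighborhood. This zero is non-degenerate, tends
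to $(a^*,b^*)$, and is holomorphic in $(t,t')$ by the implicit function theorem.
\end{proof}

\section{Horseshoes in the generic case}\label{sec:horse}
\subsection{Concatenation of Long Orbits}
Suppose that $\varphi$ has a cycle whose two gates split. We label the gates by the parity of an
integer $k$, and use the index $k$ for their data $e_k$, $e_k'$, $\epsilon_k$, $B_k$, $\delta_k$, $c_k$, $m_k$.
Let $a_k^*$ be the parameter at $e_k$ of the trajectory that leaves gate $k$. Let $b_k^*$ be the
parameter at $e'_k$ of the trajectory that arrives at gate $k$. Put
$\sigma_k=\exp(-i\epsilon_k\pi B_k)$.

Fix a large $\varrho>1$, to be specified. A sequence $(N_k)_{k\in\Z}$ of integers is
\emph{admissible} if $N_k\geq N_*$ for all $k$, and
\[ \varrho\leq N_k/N_{k\pm1}\leq2\varrho\qquad\text{for $k$ odd}. \]
Here $N_*$ is a large constant, chosen after $\varrho$. Define
\[ V_k=a_k^*N_k^{-B_k}-\sigma_kb_k^*N_{k-1}^{-B_k}. \]
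Since $\re B_k>0$ and $a_k^*b_k^*\neq0$, we can choose $\varrho$ so that one of these two terms
always has at least twice the modulus of the other. Then $|V_k|\asymp N_k^{-\re B_k}$.

A \emph{sequence of centers} is a sequence $(\zeta_k^*)$ such that
\begin{equation}\label{equ:center}
0\leq\re\zeta_k^*\leq1,\qquad
\left|\frac{c_k\exp(2\pi i\epsilon_km_k\zeta_k^*)}{V_k}-1\right|\leq\frac1{100}.
\end{equation}
Centers exist, even with the last expression equal to $0$. They satisfy
$\epsilon_k\im\zeta_k^*\asymp\log N_k$.

Let $D_k$ be the disc of center $\zeta_k^*$ and radius $1/4$. A point $\zeta_k\in D_k$ determines,
through the Fatou coordinate of gate $k$, a value $t_k\in{\mathcal O}$ with $|t_k|\asymp\log N_k$. Put
$t_k'=\exp(-i\epsilon_k\pi)t_k$. Given $M$, if $N_*$ is large then $t_k$ and $t'_{k+1}$ belong to
$\Omega(M,N_k)$ for all $k$. So Proposition \ref{pro:long} provides a Long Orbit of length $N_k$ from
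$z^{e_k}_{N_k}(t_k,a_k)$ to $z^{e'_{k+1}}_{N_k}(t'_{k+1},b_{k+1})$. Here $a_k$ and $b_{k+1}$ are
holomorphic functions of $(\zeta_k,\zeta_{k+1})$. They tend uniformly to $a_k^*$ and $b_{k+1}^*$
as $N_*\to\infty$.

The orbit that arrives at gate $k$ and the one that leaves it have the same coordinate $t_k$ there.
They have the same coordinate $u$ if and only if
\begin{equation}\label{equ:match}
\delta_k(t_k)\,t_k^{-B_k}=a_kN_k^{-B_k}-\sigma_kb_kN_{k-1}^{-B_k}.
\end{equation}
The right hand side is $V_k(1+o(1))$, by the choice of $\varrho$. The left hand side is described by
Proposition \ref{pro:split}. Hence, for $N_*$ large, Eq. (\ref{equ:match}) takes the form
\[ \exp\big(2\pi i\epsilon_km_k(\zeta_k-\zeta_k^*)\big)=1+E_k(\zeta_{k-1},\zeta_k,\zeta_{k+1}), \]
where $E_k$ is holomorphic on $D_{k-1}\times D_k\times D_{k+1}$ and $|E_k|\leq1/50$. It is
satisfied if
\begin{equation}\label{equ:fix}
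\zeta_k=\Psi_k(\zeta_{k-1},\zeta_k,\zeta_{k+1}),\qquad
\Psi_k=\zeta_k^*+\frac{\log(1+E_k)}{2\pi i\epsilon_km_k}.
\end{equation}
We have $|\Psi_k-\zeta_k^*|<1/300$. By Cauchy's estimates, the three partial derivatives of
$\Psi_k$ have modulus less than $1/30$ on the product of the concentric closed discs of radius $1/8$.
So $(\Psi_k)_{k\in\Z}$ is a contraction, of ratio $1/10$ for the supremum distance, on the
product of all these discs. We have proved the following.

\begin{pro}\label{pro:code}
For every admissible sequence and every sequence of centers, the system (\ref{equ:fix}) has a
unique solution. It satisfies $|\zeta_k-\zeta_k^*|<1/300$. It defines an orbit of $\varphi$ through
points $z_k$ such that $z_{k+1}=\varphi^{N_k}(z_k)$. The iterates between $z_k$ and $z_{k+1}$ are
non-zero and have norm $O((\log N_k)^{-\kappa})$.
\end{pro}

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem \ref{teo:general}]
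Given a large $p$, let $N=\lfloor p/(1+3\varrho/2)\rfloor$ and $N'=p-N$. For
$\omega\in\{0,1\}^{\Z}$ put
\[ N_{2j}=N+\omega_j,\qquad N_{2j+1}=N'-\omega_j . \]
These sequences are admissible. As $\omega$ varies, $V_k$ changes by a factor that tends to $1$ when
$p\to\infty$. So there is a $2$-periodic sequence of centers that satisfies Eq.
(\ref{equ:center}) for every $\omega$. Let $z(\omega)$ be the point $z_0$ of Proposition
\ref{pro:code}, and let $\Lambda$ be the set of these points. The orbits of the points of $\Lambda$ lie in a ball of radius
$O((\log p)^{-\kappa})$.

By uniqueness, $\varphi^p(z(\omega))$ is the point associated to the shifted sequence. The map
$\omega\mapsto z(\omega)$ is continuous. Indeed, the contraction couples only neighboring indices, so the
effect of $\omega_j$ on $\zeta_0$ and $\zeta_1$ decays exponentially with $|j|$.

The map is also injective. Suppose that $z(\omega)=z(\omega')$ and $\omega_j\neq\omega'_j$. Let
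$q=\varphi^{jp+N}(z(\omega))$. Then both $q$ and $\varphi(q)$ are points at gate $1$ whose coordinate $\zeta$ is
within $1/300$ of $\zeta_1^*$. But $u(q)=o(1)$, so $t(\varphi(q))-t(q)=1+o(1)$, and $d\zeta/dt=1+o(1)$.
This is a contradiction for large $p$. Thus $\varphi^p_{|\Lambda}$ is conjugate to the full shift.

We now prove hyperbolicity. The holomorphic map that sends $(\zeta_k,\zeta_{k+1})$ to the initial
point of the corresponding Long Orbit is injective, because this point determines $t_k$ and its
$N_k$-th iterate determines $t_{k+1}$. So it is a chart near $z_k$. Composing the previous chart with
$\varphi^{N_{k-1}}$, we see that $(\zeta_{k-1},\zeta_k)$ is also a chart near $z_k$. These two charts
are related by Eq. (\ref{equ:fix}). Take a tangent vector at $z_0$, and let
$(v_k,v_{k+1})$ be the components of its image at $z_k$. Differentiating Eq. (\ref{equ:fix}) gives
\[ |v_{k-1}|+|v_{k+1}|\geq29\,|v_k| . \]
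If $|v_k|\geq|v_{k-1}|$ then $|v_{k+1}|\geq28|v_k|$. If $|v_k|\geq|v_{k+1}|$ then
$|v_{k-1}|\geq28|v_k|$. Only finitely many charts occur. By the cone criterion \cite[\S6.4]{KH},
$\Lambda$ is uniformly hyperbolic of saddle type. So $\varphi$ is chaotic.

Finally, for $N$ large consider the admissible sequences
\[ N_{2j}=N+|j|+\omega_j,\qquad N_{2j+1}=\lfloor3\varrho(N+|j|)/2\rfloor-\omega_j . \]
Again the centers can be chosen independently of $\omega$, and the same argument shows that
$\omega\mapsto z_0$ is injective. Since $N_k\to\infty$ as $|k|\to\infty$, these orbits converge
to $0$ in both directions. They lie in any given neighborhood of $0$ if $N$ is large. The
directions of the points $z_k$ approach characteristic lines. By Proposition \ref{pro:long}, the directions of the points
$\varphi^{\lfloor N_k/2\rfloor}(z_k)$ approach those of the midpoints of the two homoclinic
trajectories, which are not characteristic. So there is no limit direction.
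\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
The set $\QQ_\nu$ is open and has full measure, by Lemma \ref{lem:transv} and Proposition
\ref{pro:hom}.

Suppose that $\nu=1$ and that $\varphi$ has no smooth invariant analytic curve through the origin. Let
$Z$ be homoclinic from $e$ to $e'$. By Lemma \ref{lem:glue} there are signs such that
$(e,\epsilon_0)$ and $(-e',\epsilon_1)$ split. These gates form a cycle by Remark
\ref{rem:cycle}. Theorem \ref{teo:general} gives (1).

For any $\nu$, consider the set of $\varphi\in E_\nu(r)$ that have leading part in $\QQ_\nu$ and all of whose
gates split. Its elements are chaotic, by Remark \ref{rem:cycle} and Theorem \ref{teo:general}. There
are finitely many gates, and they vary continuously with $Q\in\QQ_\nu$. By Proposition \ref{pro:gen}
the set is open. The same proposition lets us split the gates one at a time without changing a
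given finite jet. Since $\QQ_\nu$ is dense, we obtain (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Suppose that a local homeomorphism $\sigma$ conjugates $\varphi^l$ to the time one map of a local flow
$\Phi^s$. A small horseshoe contains a periodic point $z$ that is not fixed by $\varphi^l$, say
$\varphi^{lq}(z)=z$. By hyperbolicity $z$ is an isolated fixed point of $\varphi^{lq}$. For small
$s$, the points $\Phi^s(\sigma(z))$ are fixed by the $q$-th iterate of $\Phi^1$ and close to
$\sigma(z)$. So they are equal to $\sigma(z)$. Then $\sigma(z)$ is fixed by the flow, and
$\varphi^l(z)=z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jet}]
The germ $\varphi$ is the exponential of a formal vector field. By truncation, every finite jet of
$\varphi$ is the jet of the time one map of a polynomial vector field. By Theorem \ref{teo:main} it is
also the jet of a chaotic germ. These two germs are not topologically conjugate, by Corollary
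\ref{cor:flow}.
\end{proof}

\section{Building examples}\label{sec:build}
Chaotic germs can be written down explicitly. We denote by $\exp(Q)$ the time one map of $Q$.

\begin{pro}\label{pro:ex}
Let $Q\in\QQ_\nu$, let $H\in H_{\nu+1}$, and put $\varphi_\lambda=(Id+\lambda H)\circ\exp(Q)$. If $H$ is
not tangent to a saddle line, then the gates in that line split for all small $\lambda\neq0$. If this
holds for every saddle line, then $\varphi_\lambda$ is chaotic for all small $\lambda\neq0$.
\end{pro}
\begin{proof}
Use adapted coordinates and Lemma \ref{lem:mel}. For $\lambda=0$ we have $f^\pm=0$, $t_n=t_0+n$,
$A_n=t_n^Bt_0^{-B}$ and $\mu_n=H_2(1,0)\,t_{n+1}^{-1-\kappa}$, where $H_2(1,0)\neq0$. With
$\varsigma=1+\kappa+B$, the sum in the lemma is
\[ H_2(1,0)\,t_0^B\sum_{n\in\Z}(t_0+n)^{-\varsigma}=
H_2(1,0)\,t_0^B\,\frac{(-2\pi i\epsilon)^\varsigma}{\Gamma(\varsigma)}
\sum_{m\geq1}m^{\varsigma-1}\exp(2\pi i\epsilon mt_0), \]
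by the Lipschitz summation formula. This is not identically zero. The last assertion follows from
Remark \ref{rem:cycle} and Theorem \ref{teo:general}.
\end{proof}

\begin{exa}
Let $Q=(-x^2,y^2)$. The first integral $xy/(x+y)$ shows that the indices are $1,1,-1$, and that the saddle
lines are the two axes. The curve $Z(s)=(1/s,1/(1-s))$ is a homoclinic trajectory, so $Q\in\QQ_1$. Put
$X=x/(1+x)$ and $Y=y/(1-y)$. Then the rational map
\[ (x,y)\longmapsto(X+\lambda Y^3,\ Y+\lambda X^3) \]
is chaotic at the origin for all small $\lambda\neq0$.
\end{exa}

\begin{exa}
With the same notation consider $(x,y)\mapsto(X,\ Y+\lambda X^3)$. For small $\lambda\neq0$ the gates
in the line $y=0$ split, by Proposition \ref{pro:ex}. However, the first component forces periodic
points to lie in the invariant line $x=0$, where the map is $y\mapsto y/(1-y)$. So the origin is the
only periodic point of the germ. Hence one split gate is not enough in the General Theorem, and the first
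alternative in part (1) of the Main Theorem cannot be removed.
\end{exa}

\begin{thebibliography}{99}
\bibitem{Ab11} M. Abate, Open problems in local discrete holomorphic dynamics,
\emph{Anal. Math. Phys.} 1 (2011), 261--287.
\bibitem{AT} M. Abate and F. Tovena, Poincar\'e--Bendixson theorems for meromorphic connections and
holomorphic homogeneous vector fields, \emph{J. Differential Equations} 251 (2011), 2612--2684.
\bibitem{ABT} M. Astorg and L. Boc Thaler, Dynamics of skew-products tangent to the identity,
arXiv:2204.02644.
\bibitem{BT} L. Boc Thaler, Spiral domains and Lavaurs-type renormalization for parabolic germs of
$\C^2$, arXiv:2606.23247.
\bibitem{Ca} C. Camacho, On the local structure of conformal mappings and holomorphic vector fields in
$\C^2$, \emph{Ast\'erisque} 59--60 (1978), 83--94.
\bibitem{DES} A. Douady, F. Estrada and P. Sentenac, Champs de vecteurs polynomiaux sur $\C$, manuscript.
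\bibitem{Ec} J. \'Ecalle, \emph{Les fonctions r\'esurgentes, III}, Publ. Math. d'Orsay, 1985.
\bibitem{GS} V. Gelfreich and D. Sauzin, Borel summation and splitting of separatrices for the H\'enon
map, \emph{Ann. Inst. Fourier} 51 (2001), 513--567.
\bibitem{Ha} M. Hakim, Analytic transformations of $(\C^p,0)$ tangent to the identity,
\emph{Duke Math. J.} 92 (1998), 403--428.
\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical
systems}, Cambridge University Press, 1995.
\bibitem{Mo} J. Moser, \emph{Stable and random motions in dynamical systems}, Princeton University
Press, 1973.
\bibitem{Ri05} J. Rib\'on, Families of diffeomorphisms without periodic curves,
\emph{Michigan Math. J.} 53 (2005), 243--256.
\bibitem{Ri10} J. Rib\'on, Topological classification of families of diffeomorphisms without small
divisors, \emph{Mem. Amer. Math. Soc.} 207 (2010).
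\bibitem{Ri12} J. Rib\'on, Topological rigidity of unfoldings of resonant diffeomorphisms,
arXiv:1206.2886.
\bibitem{Shch} A. A. Shcherbakov, Topological classification of germs of conformal mappings with
identity linear part, \emph{Moscow Univ. Math. Bull.} 37 (1982).
\bibitem{Shi} L. P. Shilnikov, On a Poincar\'e--Birkhoff problem, \emph{Mat. Sb.} 74 (1967), 378--397.
\bibitem{Ve} W. A. Veech, Delaunay partitions, \emph{Topology} 36 (1997), 1--28.
\end{thebibliography}

\end{document}
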